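\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,esint,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PB}{\mathbf{B}}
\newcommand{\Leb}{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[Brakke's inequality and the motion law]{Brakke's inequality and the motion law\\ without regularity assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a family of integral $k$-varifolds in $\R^n$ with $L^2$ mean curvature $h$ has an $L^2$ normal velocity $v=h+u^\perp$ in the sense of Brakke. With no assumption on regularity, multiplicity or codimension, it is proved that almost all of the space-time track lies on countably many graphs, $C^2$ in space and $C^1$ in time, whose classical velocity and mean curvature are $v$ and $h$. The defect in Brakke's inequality is shown to be singular with respect to the space-time surface measure. When the flow is a graph of bounded slope, the graph is proved to be a strong solution. Its time derivative and Hessian are locally in $L^p$ whenever $u$ is, for $2\le p<4$ in every codimension and for $2\le p<\infty$ in codimension one. The bound $4$ is optimal.
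\end{abstract}

\maketitle

\section{Introduction}
Let $\{M_t\}$ be a family of $k$-dimensional surfaces in $\R^n$ with normal velocity $v$ and mean curvature vector $h$. The law $v=h$ defines the mean curvature flow, and $v=h+u^\perp$ is its forced version, in which the normal part of a vector field $u$ is added. Since singularities form in finite time, these flows are studied through weak solutions such as the level-set flow \cite{CGG,ES} and the Brakke flow \cite{Br}. In the latter the surfaces are integral varifolds and there is no parametrization to differentiate. Instead, a normal vector field $v$ is declared to be the velocity if
\begin{equation}\label{intro1}
\frac{d}{dt}\int_{M_t}\phi\,d\mathcal H^k\le\int_{M_t}\{(\nabla\phi-\phi h)\cdot v+\partial_t\phi\}\,d\mathcal H^k
\quad\mbox{for all test functions }\phi\ge0,
\end{equation}
where area is counted with multiplicity. For smooth families, \eqref{intro1} singles out the usual velocity \cite[Chapter 2]{Ton-b}. This paper asks how much of that fact survives when nothing is known about the regularity of $M_t$.

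The question arose in the local regularity theory. Assume that
\begin{equation}\label{power}
\int\Big(\int_{M_t}|u|^p\,d\mathcal H^k\Big)^{q/p}dt<\infty
\end{equation}
for some $p,q\in[2,\infty)$ with
\begin{equation}\label{power2}
\alpha:=1-\frac kp-\frac2q>0.
\end{equation}
Kasai and Tonegawa \cite{KT} showed that a unit density flow which is weakly close to a plane is then the graph of a $C^{1,\alpha}$ function $f$. It is a classical solution if $u$ is H\"older continuous \cite{Ton}. For $u$ as in \eqref{power} and \eqref{power2}, Mori, Tomimatsu and Tonegawa \cite{MTT} proved that $\partial_tf,\nabla^2f\in L^{p,q}$ and that the equation holds almost everywhere, provided that $k=n-1$ and $\partial_tf$ is a signed Radon measure. Motegi \cite{Mot} removed both provisos, as well as \eqref{power2}. His theorem applies to every graph for which $f$ and $\nabla f$ are continuous in space-time, and his estimates depend on the modulus of continuity of $\nabla f$.

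Much less is known for flows which are not $C^1$ graphs. Mugnai and R\"oger \cite{MR} showed that $(v,1)$ lies in the tangent plane of the space-time measure wherever such a plane exists. This has been used on the reduced boundaries of phases which are known to be $BV$ in space-time, see \cite{ST}. For general Brakke flows with $u=0$, Liu and Workman \cite{LW} recently proved that the track is rectifiable in the parabolic metric. That notion allows a $\frac12$-H\"older dependence on time, so it does not provide a velocity.

We show that the pointwise motion law needs no extra hypothesis at all, and that a bound on the slope suffices for a strong solution.

\begin{theorem}\label{main-brief}
Suppose that integral varifolds $M_t$ of any dimension and codimension satisfy \eqref{intro1} with $v=h+u^\perp$, where $h$ and $u$ are locally square integrable.
\begin{enumerate}
\item Almost all of the track lies on countably many graphs, $C^2$ in space and $C^1$ in time, which satisfy $v=h+u^\perp$ classically at almost every point they share with the track. The difference between the two sides of \eqref{intro1} is a singular measure.
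\item If $M_t$ is the graph of a bounded function $f$ with bounded $\nabla f$, then $f$ is a strong solution and \eqref{intro1} is an equality. Moreover, \eqref{power} implies $\partial_tf,\nabla^2f\in L^{p,q}_{loc}$ if $2\le p=q<4$, and for all $p,q\in(2,\infty)$ if $k=n-1$.
\end{enumerate}
\end{theorem}

The first part is a parabolic counterpart of Menne's second order rectifiability theorem \cite{Men}, which we apply to the time slices. It implies that a flow has at most one velocity in the sense of Brakke. In the second part the slope need not be small or continuous, and the graph may really be singular. The cone of Lawson and Osserman \cite{LO} is an example, and it shows that the conclusion fails at $p=4$. Along the way we prove that a Lipschitz graph of any codimension with $h\in L^2$ is locally $W^{2,2}$. For $k=2$ and mean curvature in $L^r$ with $r>2$, see \cite{HMT} for a regularity theorem which uses vertical variations only.

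The proofs run as follows. Brakke's inequality makes $(v,1)$ times the space-time measure a normal $1$-current, which splits into curves by Smirnov's theorem \cite{Smi}. Two points of the track at different times can be moved along such curves into a common time slice and compared there. This gives differentiability in time. The defect is found by following the mass ratio along one curve. For graphs, a single test function controls $\partial_tf$, and the work lies in estimating $\nabla^2f$. We first bound the scale below which the oscillation of $\nabla f$ decays. This is a compactness argument in the spirit of Caffarelli \cite{Caf} and of Cheeger and Naber \cite{CN}, and the number $4$ enters as the parabolic codimension of the singular set when $u=0$. We then freeze the coefficients separately at each point, as in \cite{CFL}.

Section \ref{results} contains the assumptions and the precise statements. The first part of Theorem \ref{main-brief} is proved in Sections \ref{law} and \ref{defect}, and the second part in Sections \ref{time} and \ref{hess}.

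\section{Main results}\label{results}
\subsection{Basic notation}
Let $1\le k<n$ and $m:=n-k$, and write $w=(w',w'')\in\R^k\times\R^m$. Open Euclidean balls are denoted by $B_r(x)$, the volume of the unit ball of $\R^k$ by $\omega_k$, and the mean of $F$ over a set $W$ by $(F)_W$. The parabolic distance is $d((x,t),(x',t')):=\max\{|x-x'|,|t-t'|^{1/2}\}$, and its open balls are denoted by $\PB_r(z)$. The symbol $\nabla$ refers to the space variables. A $k$-plane $S$ is identified with the orthogonal projection onto it. Repeated indices are summed, and $L^{p,q}:=L^q_tL^p_x$. For varifolds we refer to \cite{Sim}.

An \emph{evolving graph} is a subset of $\R^n\times\R$ which, after a rotation of $\R^n$, has the form $\Gamma=\{(x,g(x,t),t)\}$ with $g:\R^k\times\R\to\R^m$. It is called Lipschitz or $C^1$ if $g$ is so in the Euclidean sense, jointly in $(x,t)$. It is called $C^{2,1}_{x,t}$ if $g$, $\nabla g$, $\nabla^2g$ and $\partial_tg$ exist and are continuous. The tangent plane of its time slice is denoted by $T_\Gamma$. Its velocity and mean curvature are
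\begin{equation}\label{classical}
v_\Gamma=(0,\partial_tg)^\perp,\qquad h_\Gamma=(0,a^{ij}(\nabla g)\partial_{ij}g)^\perp,\qquad (a^{ij}(P)):=({\rm Id}+P^{\top}P)^{-1}.
\end{equation}
We have $w^\perp=(0,w''-\nabla g\,w')^\perp$, and $y\mapsto(0,y)^\perp$ is injective. Hence $v_\Gamma=h_\Gamma+u^\perp$ is the system
\begin{equation}\label{pde}
\partial_tg=a^{ij}(\nabla g)\,\partial_{ij}g+u''-\nabla g\,u'.
\end{equation}

\subsection{Setting of the problem}\label{setting}
Let $U\subset\R^n$ be open and let $I$ be an open interval. Let $\{\mu_t\}_{t\in I}$ be a Borel family of Radon measures on $U$ such that $d\mu:=d\mu_t\,dt$ is a Radon measure. We assume the following.
\begin{enumerate}
\item[(A1)] For a.e.~$t$, $\mu_t$ is the weight of an integral $k$-varifold with approximate tangent plane $T(\cdot,t)$ and generalized mean curvature $h(\cdot,t)$, that is,
\begin{equation}\label{fv}
\int\dv_T\eta\,d\mu_t=-\int h\cdot\eta\,d\mu_t\quad\mbox{for all }\eta\in C^1_c(U;\R^n).
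\end{equation}
\item[(A2)] $h$ and $v$ are Borel vector fields in $L^2_{loc}(\mu)$, and $Tv=0$ holds $\mu$-a.e.
\item[(A3)] For every non-negative $\phi\in C^1_c(U\times I)$,
\[
\xi(\phi):=\int\{(\nabla\phi-\phi h)\cdot v+\partial_t\phi\}\,d\mu\ge0.
\]
\end{enumerate}
Since $Th=0$ by \cite[Chapter 5]{Br}, the fields $v$ allowed in (A2) are exactly those of the form $h+u^\perp$ with $u\in L^2_{loc}(\mu)$. We fix such a $u$.

Being non-negative, $\xi$ is a Radon measure, as observed in \cite{MTT}. We call it the \emph{defect measure}. Thus $t\mapsto\int\varphi\,d\mu_t$ agrees a.e.~with a $BV_{loc}$ function for each $\varphi\in C^1_c(U)$. Using a countable dense set of $\varphi$, we find a set $I_0\subset I$ of full measure such that
\begin{equation}\label{slice}
\int\phi(\cdot,t)\,d\mu_t\Big|_{t=t_1}^{t_2}+\int_{U\times(t_1,t_2)}\phi\,d\xi
=\int_{t_1}^{t_2}\!\!\int\{(\nabla\phi-\phi h)\cdot v+\partial_t\phi\}\,d\mu_tdt
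\end{equation}
for all $t_1<t_2$ in $I_0$ and all $\phi\in C^1_c(U\times[t_1,t_2])$. We may assume that (A1) holds, with $h(\cdot,t)\in L^2_{loc}(\mu_t)$, for every $t\in I_0$.

We also recall the usual tilt estimate. Let $S$ be a $k$-plane, $Y_0\in\R^n$ and $\varrho(Y):=|S^\perp(Y-Y_0)|$. For $\varphi\in C^1_c(U)$, the choice $\eta=\varphi^2S^\perp(Y-Y_0)$ in \eqref{fv} and Young's inequality give
\begin{equation}\label{tilt}
\int\varphi^2|T-S|^2\,d\mu_t\le C\int(|\nabla\varphi|^2\varrho^2+\varphi^2|h|\varrho)\,d\mu_t.
\end{equation}

\subsection{Statement of main results}
\begin{theorem}\label{main1}
Assume {\rm(A1)--(A3)}.
\begin{enumerate}
\item There are countably many compact sets $K_j$ covering $\mu$-almost all of $U\times I$, and $C^{2,1}_{x,t}$ evolving graphs $\Gamma_j\supset K_j$, such that
\[
T=T_{\Gamma_j},\qquad v=v_{\Gamma_j},\qquad h=h_{\Gamma_j}\qquad\mbox{on }K_j.
\]
In particular, $\Gamma_j$ satisfies \eqref{pde} $\mu$-a.e.~on $K_j$. The field $v$ is determined $\mu$-a.e.~by $\mu$.
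\item The measures $\xi$ and $\mu$ are mutually singular.
\end{enumerate}
\end{theorem}

For a graph, we regard $h$, $v$ and $u$ also as functions of $(x,t)\in\R^k\times\R$.

\begin{theorem}\label{main2}
Assume {\rm(A1)--(A3)} with $U=\Omega\times\R^m$, where $\Omega\subset\R^k$ is a ball. Let $f:\Omega\times I\to\R^m$ be bounded and measurable, and let $L\in[1,\infty)$. Suppose that, for a.e.~$t$, $f(\cdot,t)$ is Lipschitz with $|\nabla f|\le L$ and $\mu_t$ is the restriction of $\mathcal H^k$ to its graph.
\begin{enumerate}
\item We have $\partial_tf,\nabla^2f\in L^2_{loc}(\Omega\times I)$, the function $f$ satisfies \eqref{pde} a.e., and $\xi=0$.
\item If $2\le p<4$ and $u\in L^p_{loc}$, then $\partial_tf,\nabla^2f\in L^p_{loc}$.
\item Let $k=n-1$, and let $p,q\in[2,\infty)$ satisfy either $p,q>2$ or \eqref{power2}. If $u\in L^{p,q}_{loc}$, then $\partial_tf,\nabla^2f\in L^{p,q}_{loc}$.
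\end{enumerate}
\end{theorem}

\begin{remark}
These statements are sharp in the following respects.

(a) The $\Gamma_j$ cannot be taken $C^2$ in $(x,t)$. Consider the parallel planes $f=f(t)$, where $f'$ is continuous and nowhere approximately differentiable. Also, $\xi$ need not vanish in Theorem \ref{main1}, since a plane may suddenly disappear.

(b) The bound on the slope cannot be dropped from Theorem \ref{main2}. The smooth curves $x=y^3+t$ are the graphs of $f=(x-t)^{1/3}$, and $\partial_tf\notin L^2_{loc}$.

(c) The Lawson--Osserman cone \cite{LO} is the stationary graph of a nonlinear, $1$-homogeneous Lipschitz map $f:\R^4\to\R^3$ which is smooth away from $0$. Here $u=0$, while $\nabla^2f$ is homogeneous of degree $-1$ and hence not in $L^4_{loc}$. By taking products, Theorem \ref{main2}(2) fails for $p\ge4$ whenever $k\ge4$ and $n-k\ge3$.

We do not know whether Theorem \ref{main2}(3) holds when exactly one of $p,q$ equals $2$ and \eqref{power2} fails.
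\end{remark}

\begin{remark}
The sign of $\xi$ plays no role in Section \ref{law}. Hence Theorem \ref{main1}(1) also holds for the $L^2$-flows of \cite{MR}, for which $\xi$ is a signed Radon measure.
\end{remark}

\section{Proof of Theorem \ref{main1}: the motion law}\label{law}
Let $\theta(X,t)$ be the $k$-dimensional density of $\mu_t$ at $X$, taken to be $0$ where no finite density exists. If $\Gamma$ is a Lipschitz or $C^1$ evolving graph, the area formula on each time slice gives
\begin{equation}\label{area}
\int_\Gamma\phi\,d\mu=\iint(\phi\,\theta)(x,g(x,t),t)\,J(\nabla g)\,dxdt,\qquad J(P):=\sqrt{\det({\rm Id}+P^\top P)}.
\end{equation}
We begin by finding trajectories of $v$ inside any set of positive measure.

\begin{lemma}\label{curve}
Let $W\subset U\times I$ be a Borel set with $\mu(W)>0$. Then there is a $C^1$ map $\gamma:\R\to\R^n$ with bounded derivative such that
\[
\Leb^1\big(\{t:(\gamma(t),t)\in W,\ \gamma'(t)=v(\gamma(t),t)\}\big)>0.
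\]
\end{lemma}
\begin{proof}
Take $0\le\zeta\in C^1_c(U\times I)$ with $\int_W\zeta\,d\mu>0$. By (A3), the vector measure $\nu:=\zeta\,(v,1)\mu$ on $\R^{n+1}$ has divergence
\[
(\nabla\zeta\cdot v+\partial_t\zeta-\zeta\,h\cdot v)\mu-\zeta\xi,
\]
which is a finite measure. We use Smirnov's theorem \cite{Smi} in the form of \cite[Theorem 5.5]{AM}. It says that such a $\nu$ satisfies $|\nu|=\int\mathcal H^1\llcorner R_a\,da$ for a family of $1$-rectifiable sets $R_a$ whose tangent lines are $\mathcal H^1$-a.e.~spanned by $d\nu/d|\nu|$. Since $|\nu|(W)>0$, some $C^1$ curve contains a subset of $W$ of positive length on which its tangent is parallel to $(v,1)$. Near a density point of this subset, the curve is a $C^1$ graph over the $t$-axis. Extending this graph gives $\gamma$.
\end{proof}

\begin{lemma}\label{rect}
Countably many $C^1$ evolving graphs cover $\mu$-almost all of $U\times I$.
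\end{lemma}
\begin{proof}
For a $k$-plane $S$ and $j\in\mathbb N$, let $W(S,j)$ be the Borel set of all $(X,t)$ such that $B_{1/j}(X)\subset U$ and, for $0<r<1/j$,
\[
\mu_t(B_r(X))\ge\frac{\omega_kr^k}2,\qquad
\mu_t\Big(\Big\{Y\in B_r(X):|S^\perp(Y-X)|>\frac{|Y-X|}4\Big\}\Big)\le\frac{\omega_kr^k}{4\cdot16^k}.
\]
By (A1), these sets cover $\mu$-almost all points as $S$ runs through a countable dense set. It is thus enough to cover a compact set $K\subset W(S,j)$ of diameter less than $1/(2j)$. Within one time slice, we have the familiar cone condition
\begin{equation}\label{cone}
|S^\perp(Y-X)|\le|S(Y-X)|\qquad\mbox{if }(X,t),(Y,t)\in K.
\end{equation}
Indeed, suppose not and put $\delta:=|Y-X|$. Then $|S^\perp(Y-X)|>\delta/2$, so $B_{\delta/8}(Y)$ is contained in the set in the second condition above with $r=2\delta$. This contradicts the first condition at $Y$.

To compare different times, let $K^i$ be the set of $(X,t)\in K$ for which there is an $i$-Lipschitz map $\gamma:\R\to\R^n$ with $\gamma(t)=X$ and
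\[
\Leb^1(\{\tau\in\mathcal I:(\gamma(\tau),\tau)\in K\})\ge\tfrac23\Leb^1(\mathcal I)
\]
for all compact intervals $\mathcal I\ni t$ of length at most $1/i$. The characteristic function of $K$ is upper semicontinuous, so $K^i$ is compact by the Arzel\`a--Ascoli theorem and Fatou's lemma. The set $W:=K\setminus\bigcup_iK^i$ is $\mu$-null. Otherwise, take $\gamma$ from Lemma \ref{curve} and a density point $t$ of the set of times given there. Then $(\gamma(t),t)$ belongs both to $W$ and to $K^i$ for large $i$, which is absurd.

Now let $(X_1,t_1),(X_2,t_2)\in K^i$ with $0<t_2-t_1\le1/i$, and let $\gamma_1,\gamma_2$ be the associated curves. Since $\frac23+\frac23>1$, there is $\tau\in[t_1,t_2]$ at which both curves are in $K$. We have $|\gamma_1(\tau)-X_1|+|\gamma_2(\tau)-X_2|\le i(t_2-t_1)$, so \eqref{cone} at time $\tau$ yields
\[
|S^\perp(X_2-X_1)|\le|S(X_2-X_1)|+2i\,|t_2-t_1|.
\]
This also holds for $t_1=t_2$. Hence $K^i$ is contained in finitely many Lipschitz evolving graphs. A Lipschitz function agrees with a $C^1$ function outside a set of arbitrarily small measure \cite[Section 6.6]{EG}, and the lemma follows from \eqref{area}.
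\end{proof}

\begin{lemma}\label{vel}
For every $C^1$ evolving graph $\Gamma$, we have $T=T_\Gamma$ and $v=v_\Gamma$ $\mu$-a.e.~on $\Gamma$.
\end{lemma}
\begin{proof}
The first identity is the locality of approximate tangent planes on each time slice. Let $W$ be the set of points of $\Gamma$ at which $(v,1)$ is not tangent to $\Gamma$. If $\mu(W)>0$, take $\gamma$ from Lemma \ref{curve}. At a density point of the set of times given there, $(\gamma',1)=(v,1)$ is tangent to $\Gamma$, a contradiction. So $\mu(W)=0$. Finally, $v_\Gamma$ is the only vector $w$ normal to $T_\Gamma$ for which $(w,1)$ is tangent to $\Gamma$.
\end{proof}

We need the parabolic version of Whitney's extension theorem, whose proof we recall. Below, $\partial^\beta$ is one of $1,\partial_i,\partial_{ij},\partial_t$, with weight $|\beta|=0,1,2,2$ respectively. A \emph{jet} is the sum of a polynomial of degree at most two in $x$ and a linear function of $t$.

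\begin{lemma}\label{whitney}
Let $K\subset\R^k\times\R$ be compact and let $\pi_z$, $z\in K$, be jets such that
\begin{equation}\label{compat}
|\partial^\beta(\pi_z-\pi_{z'})(z')|=o(d(z,z')^{2-|\beta|})\quad\mbox{uniformly on $K$ as }d(z,z')\to0.
\end{equation}
Then there is a $C^{2,1}_{x,t}$ function $\tilde g$ with $\partial^\beta\tilde g(z)=\partial^\beta\pi_z(z)$ for all $z\in K$.
\end{lemma}
\begin{proof}
Take a Whitney partition of unity $\{\varphi_i\}$ of the complement of $K$ for the metric $d$. The supports have bounded overlap, their diameters $r_i$ are comparable to their distances from $K$, and $|\partial^\beta\varphi_i|\le Cr_i^{-|\beta|}$. Let $z_i\in K$ be nearest to $\spt\varphi_i$. Put $\tilde g(z):=\pi_z(z)$ on $K$ and $\tilde g:=\sum\varphi_i\pi_{z_i}$ elsewhere.

Let $z'\notin K$. If $z\in K$ is nearest to $z'$, then Leibniz's rule for $\tilde g-\pi_z=\sum\varphi_i(\pi_{z_i}-\pi_z)$ and \eqref{compat} give
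\[
|\partial^\beta(\tilde g-\pi_z)(z')|=o(d(z,z')^{2-|\beta|}).
\]
One more use of \eqref{compat} extends this to all $z\in K$. Together with \eqref{compat}, it shows that each $\partial^\beta\tilde g$ exists at the points of $K$, has the stated value, and is continuous there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(1)]
The uniqueness of $v$ follows from Lemmas \ref{rect} and \ref{vel}. For the rest, it suffices to consider the part of $\mu$ on one $C^1$ evolving graph $\Gamma$, given by $g$. Let $W:=\{(x,t):\theta(x,g(x,t),t)>0\}$. For $z=(x,t)$ and a symmetric $\R^m$-valued bilinear form $H$, set
\begin{gather*}
\pi_{z,H}(y,\tau):=g(z)+\nabla g(z)(y-x)+\tfrac12H(y-x,y-x)+\partial_tg(z)(\tau-t),\\
\eps_r(z,H):=\fint_{\PB_r(z)}\min\{1,r^{-2}|g-\pi_{z,H}|\}.
\end{gather*}
The set of $(z,H)$ with $\lim_{r\to0}\eps_r(z,H)=0$ is Borel, and each $z$ admits at most one such $H$. This set is therefore the graph of a Borel function $H(z)$ with Borel domain.

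Menne's theorem \cite[Theorem 1]{Men} states that an integral varifold of locally bounded first variation is covered, up to a null set, by countably many $C^2$ submanifolds, and that their mean curvature vectors agree a.e.~with $h$. Hence, for a.e.~$t$ and a.e.~$x$ with $z=(x,t)\in W$, there is a $C^2$ function $\hat g$ near $x$ with two properties: the set $\{\hat g=g(\cdot,t)\}$ has density one at $x$, and the graph of $\hat g$ has mean curvature $h$ over $x$. Since $g$ is $C^1$ in $(x,t)$, we also have
\[
g(y,\tau)-g(y,t)-\partial_tg(z)(\tau-t)=o(r^2)\quad\mbox{uniformly for }(y,\tau)\in\PB_r(z).
\]
These facts show that $\eps_r(z,\nabla^2\hat g(x))\to0$. By Fubini's theorem, for a.e.~$z\in W$ the form $H(z)$ is defined and $h=(0,a^{ij}(\nabla g)H_{ij})^\perp$.

By Egorov's theorem, almost all of $W$ is a countable union of compact sets $K$ on which this identity and those of Lemma \ref{vel} hold and $\eps_r(z,H(z))\to0$ uniformly. Write $\pi_z:=\pi_{z,H(z)}$. For $z,z'\in K$ and $r=d(z,z')$, we have $\PB_r(z')\subset\PB_{2r}(z)$, and so
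\[
\fint_{\PB_r(z')}\min\{1,r^{-2}|\pi_z-\pi_{z'}|\}\le C\{\eps_{2r}(z,H(z))+\eps_r(z',H(z'))\}.
\]
In the finite dimensional space of jets, convergence in measure on $\PB_1(0)$ implies convergence of the coefficients. After rescaling, we obtain \eqref{compat}. The graph of the function $\tilde g$ of Lemma \ref{whitney} has tangent plane $T$, velocity $v$ and mean curvature $h$ over $K$. In view of \eqref{area}, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{main1}: the defect measure}\label{defect}
The idea is the following. At typical points, the mass ratio at scale $r$ differs from the density by $O(r^2)$. An absolutely continuous defect would lower this ratio by an amount of order $\tau$ in time $\tau$, and the two facts conflict when $\tau$ is a large multiple of $r^2$.

We use a theorem of Sch\"atzle \cite[Theorem 3.1]{Sch}: the height excess and the tilt excess of a $C^2$-rectifiable integral varifold with $h\in L^2_{loc}$ decay quadratically almost everywhere. By \cite{Men}, it applies to $\mu_t$ for $t\in I_0$. Thus, for $\mu$-a.e.~$(X,t)$, there are $c_1,r_0>0$ such that, with $S=T(X,t)$,
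\begin{equation}\label{quad}
\int_{B_r(X)}\Big(\frac{|S^\perp(Y-X)|^2}{r^4}+\frac{|T-S|^2}{r^2}+|h|^2\Big)\,d\mu_t(Y)\le c_1r^k\quad\mbox{for }0<r<r_0.
\end{equation}

Suppose that $\xi$ is not singular with respect to $\mu$. Then there is a compact set $K\subset U\times I_0$ with $\mu(K)>0$, contained in a $C^1$ evolving graph $\Gamma$, such that
\begin{itemize}
\item $\xi\ge\delta\,\mu\llcorner K$ for some $\delta>0$;
\item on $K$, $\theta$ is a constant positive integer and the restrictions of $h$ and $v$ are continuous;
\item \eqref{quad} holds on $K$ with fixed $c_1$ and $r_0$.
\end{itemize}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ which is $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$, and let $\varphi_r(Y):=\chi(|Y|/r)$. Note that
\begin{equation}\label{radial}
|T^\perp\nabla\varphi_r(Y)|\le Cr^{-2}|T^\perp Y|\le C(r^{-2}|S^\perp Y|+r^{-1}|T-S|)\quad\mbox{for }|Y|\le r.
\end{equation}

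\begin{lemma}\label{ratio}
There is a constant $c_2$ such that, for $(X,t)\in K$ and $0<r<r_0$,
\[
\Big|r^{-k}\int\varphi_r(Y-X)\,d\mu_t(Y)-\theta\int_{\R^k}\chi(|x|)\,dx\Big|\le c_2r^2.
\]
\end{lemma}
\begin{proof}
Let $X=0$. From \eqref{fv} with $\eta=\varphi_rY$ and from $Th=0$,
\[
\frac d{dr}\Big(r^{-k}\int\varphi_r\,d\mu_t\Big)=r^{-k-1}\int(\varphi_rh-\nabla\varphi_r)\cdot T^\perp Y\,d\mu_t.
\]
By \eqref{quad} and \eqref{radial}, the right-hand side is at most $Cr$ in absolute value. Integrate from $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(2)]
We project to $\R^k\times\R$ in the coordinates of $\Gamma$. For $\mu$-a.e.~$Z\in K$, the projection of $K$ has density one at the projection of $Z$ with respect to parabolic balls, and
\begin{equation}\label{off}
\int_{\PB_r(Z)\setminus K}(1+|h|^2+|v|^2)\,d\mu=o(r^{k+2}).
\end{equation}
To see \eqref{off}, let $O\supset K$ be open and project the measure $(1+|h|^2+|v|^2)\mu\llcorner(O\setminus K)$. The upper limit of $r^{-k-2}$ times the integral in \eqref{off} is bounded by a constant times the parabolic Lebesgue derivative of the projected measure. The integral of this derivative is at most the total mass, which is arbitrarily small for suitable $O$.

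By Lemma \ref{curve}, we can choose such a point $Z_0=(X_0,t_0)$ and a sequence of points $(X_1,t_1)\in K$ with
\[
\tau:=t_1-t_0\downarrow0,\qquad w:=(X_1-X_0)/\tau\to v(Z_0).
\]
Fix $R\ge8$, and put $r:=\sqrt\tau/R$ and $\mathcal D:=B_{8r}(X_0)\times(t_0,t_1)\subset\PB_{Rr}(Z_0)$. The symbols $O$ and $o$ below refer to this sequence and may depend on $R$. By \eqref{area}, \eqref{off} and the continuity of $h$ and $v$ on $K$,
\begin{equation}\label{leb}
\int_{\mathcal D}(1+|h|^2+|v|^2)\,d\mu=O(r^{k+2}),\qquad\int_{\mathcal D}|v-w|^2\,d\mu=o(r^{k+2}).
\end{equation}

We first carry \eqref{quad} from $t_0$ to later times. Let $S:=T(Z_0)$ and $\varrho(Y):=|S^\perp(Y-X_0)|$. Take a cutoff function $\zeta\in C^1_c(B_{8r}(X_0))$ with $\zeta=1$ on $B_{4r}(X_0)$ and $|\nabla\zeta|\le1/r$. Let $\mathcal E$ be the supremum of $\int\zeta^2\varrho^2\,d\mu_t$ over $t\in I_0\cap[t_0,t_1]$, which is finite by \eqref{slice}. Since $|\nabla(\zeta^2\varrho^2)|\le C\zeta\varrho$, we obtain from \eqref{slice} and \eqref{quad}
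\[
\mathcal E\le Cr^{k+4}+C(\tau\mathcal E)^{1/2}\Big(\int_{\mathcal D}|v|^2\,d\mu\Big)^{1/2}+Cr^2\int_{\mathcal D}|h||v|\,d\mu.
\]
Thus $\mathcal E=O(r^{k+4})$ by \eqref{leb}. With \eqref{tilt}, this gives
\begin{equation}\label{quad2}
\int_{t_0}^{t_1}\!\!\int_{B_{2r}(X_0)}(r^{-4}\varrho^2+r^{-2}|T-S|^2)\,d\mu_tdt=O(r^{k+2}).
\end{equation}

Now let $\phi(Y,t):=\varphi_r(Y-X_0-(t-t_0)w)$. Its center moves by $|w|\tau=O(r^2)$. Hence, for $t_0\le t\le t_1$ and small $r$, it is supported in $B_{2r}(X_0)$ and equals $1$ on $B_{r/4}(X_0)$. Moreover, \eqref{radial}, \eqref{leb} and \eqref{quad2} show that
\begin{equation}\label{normal}
\int_{\mathcal D}|T^\perp\nabla\phi-\phi h|^2\,d\mu=O(r^{k+2}).
\end{equation}
We have $\partial_t\phi=-\nabla\phi\cdot w$, and $\int T\nabla\phi\cdot w\,d\mu_t=-\int\phi\,h\cdot w\,d\mu_t$ by \eqref{fv}. Since $v$ is normal, \eqref{slice} becomes
\[
\int_{\mathcal D}\phi\,d\xi=\int\varphi_r(\cdot-X_0)\,d\mu_{t_0}-\int\varphi_r(\cdot-X_1)\,d\mu_{t_1}+\int_{\mathcal D}(T^\perp\nabla\phi-\phi h)\cdot(v-w)\,d\mu.
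\]
By Lemma \ref{ratio}, \eqref{leb} and \eqref{normal}, the right-hand side is at most $2c_2r^{k+2}+o(r^{k+2})$.

On the other hand, $\Gamma$ is $C^1$ and $\tau=o(r)$. So there is $c>0$, independent of $R$, such that $\phi=1$ on the part of $\Gamma$ over $B_{cr}(X_0')\times(t_0,t_1)$ for small $r$. By \eqref{area} and the density property of $Z_0$,
\[
\int_{\mathcal D}\phi\,d\xi\ge\delta\,\omega_kc^kR^2r^{k+2}-o(r^{k+2}).
\]
Therefore $\delta\,\omega_kc^kR^2\le2c_2$ for every $R\ge8$, which is impossible.
\end{proof}

\section{Proof of Theorem \ref{main2}: the time derivative}\label{time}
In \cite{MTT}, Brakke's inequality is tested with the distance to the moving graph, and in \cite{Mot} with the vertical coordinates. We use the vertical distance to the graph at one fixed time. From now on, constants may depend on $n$ and $L$.

\begin{lemma}\label{dt}
Under the assumptions of Theorem \ref{main2}, $f$ has a continuous representative, $\partial_tf\in L^2_{loc}$, and $v=(0,\partial_tf)^\perp$ a.e.
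\end{lemma}
\begin{proof}
We may assume that the hypotheses on $f(\cdot,t)$ hold for all $t\in I_0$. Since $f$ is bounded, test functions need no cutoff in $y\in\R^m$. Let $0\le\varphi\in C^1_c(\Omega)$, let $t_1<t_2$ be in $I_0$, and let $f^\eps$ be a mollification of $f(\cdot,t_1)$. Use $\varphi(x)(\eps^2+|y-f^\eps(x)|^2)^{1/2}$ in \eqref{slice}. The gradient of the second factor is bounded by $1+L$. Dropping the term with $\xi$ and letting $\eps\to0$, we get
\begin{equation}\label{incr}
\begin{split}
\int\varphi\,|f(x,t_2)-f(x,t_1)|\,dx\le{}&C\int_{t_1}^{t_2}\!\!\int\varphi|v|\,dxdt\\
&+C\int_{t_1}^{t_2}\!\!\int|f(x,t)-f(x,t_1)|\,(|\nabla\varphi|+\varphi|h|)|v|\,dxdt.
\end{split}
\end{equation}
Hence $t\mapsto f(\cdot,t)$ extends from $I_0$ to a continuous map $I\to L^1_{loc}(\Omega)$. By the bound on $\nabla f$, the extension is continuous in $(x,t)$.

Now take $t_2=t_1+\tau$, divide \eqref{incr} by $\tau$, and integrate over $t_1\in(a,b)\Subset I$. By the continuity of $f$, the last term disappears as $\tau\to0$, so that
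\[
\limsup_{\tau\downarrow0}\int_a^b\!\!\int\varphi\,\frac{|f(x,t+\tau)-f(x,t)|}\tau\,dxdt\le C\int_a^b\!\!\int\varphi|v|\,dxdt.
\]
Since $\varphi$, $a$ and $b$ are arbitrary, $\partial_tf$ is a function with $|\partial_tf|\le C|v|$. Thus $f\in W^{1,2}_{loc}(\Omega\times I)$. Locally, $f$ and its first derivatives then agree with those of a $C^1$ function outside a set of arbitrarily small measure \cite[Section 6.6]{EG}. The formula for $v$ follows from Lemma \ref{vel}.
\end{proof}

What remains is a question about a parabolic system. We call an $\R^m$-valued function $f$ on an open subset of $\R^k\times\R$ \emph{admissible} if it is continuous, $|\nabla f|\le L$, $\partial_tf\in L^2_{loc}$, and for a.e.~$t$ its graph has a generalized mean curvature $h$ which is $L^2_{loc}$ in $(x,t)$. For such an $f$ we put
\[
v:=(0,\partial_tf)^\perp,\qquad u:=v-h.
\]
In Theorem \ref{main2} this amounts to replacing $u$ by $u^\perp$. Admissibility is preserved by the scaling $f\mapsto r^{-1}f(rx,r^2t)$, under which $u$ becomes $r\,u(rx,r^2t)$.

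With $J$ as in \eqref{area}, let $A:=DJ$ and $N(P):=J(P)({\rm Id}+PP^\top)^{-1}$. The matrix $N(P)$ is uniformly positive definite for $|P|\le L$. Vertical vector fields in \eqref{fv} give $\dv A(\nabla f)=J(\nabla f)h''$. For the graph of $P$, the last $m$ components of $(0,y)^\perp$ are $({\rm Id}+PP^\top)^{-1}y$. Hence an admissible $f$ satisfies, in the sense of distributions,
\begin{equation}\label{system}
N(\nabla f)\,\partial_tf-\dv A(\nabla f)=G:=J(\nabla f)u''.
\end{equation}
Applying the same two facts and \eqref{classical} to quadratic polynomials, we find that for every constant matrix $P$,
\begin{equation}\label{lin}
N(P)\,\partial_tw-\dv(DA(P)\nabla w)=N(P)\,\mathsf L_Pw,\qquad\mathsf L_P:=\partial_t-a^{ij}(P)\partial_{ij}.
\end{equation}

\begin{lemma}\label{energy}
Let $f$ be admissible with $\nabla^2f\in L^2_{loc}$. Then $h$ is given by \eqref{classical}, and \eqref{slice} holds with $\xi=0$ for all $t_1<t_2$. Moreover, for $|P|\le L$ and $\varphi=\varphi(x,t)\in C^1_c$,
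\begin{equation}\label{en}
\iint\varphi^2|\partial_tf|^2\le C\iint\big\{(|\nabla\varphi|^2+|\varphi\,\partial_t\varphi|)\,|\nabla f-P|^2+\varphi^2|u|^2\big\}.
\end{equation}
\end{lemma}
\begin{proof}
Let $J_P(\cdot):=J(\cdot)-J(P)-A(P)\cdot(\,\cdot-P)$. For smooth $f$ the first two claims are classical, and integration by parts gives
\[
\iint\varphi^2\,\partial_tf\cdot\dv A(\nabla f)=\iint\big\{\partial_t(\varphi^2)J_P(\nabla f)-\partial_tf\cdot(A(\nabla f)-A(P))\nabla(\varphi^2)\big\}.
\]
In general we mollify, as in \cite[Lemma 3.1]{MTT}. The gradients converge boundedly a.e.~and the time derivatives and Hessians converge in $L^2_{loc}$, so all three identities persist. No times need be excluded in \eqref{slice}, because $\partial_tf,\nabla^2f\in L^2_{loc}$ implies that $t\mapsto\nabla f(\cdot,t)$ is continuous in $L^2_{loc}$. For \eqref{en}, multiply \eqref{system} by $\varphi^2\partial_tf$, and use $|J_P(\nabla f)|\le C|\nabla f-P|^2$ and Young's inequality.
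\end{proof}

\section{Proof of Theorem \ref{main2}: the second derivatives}\label{hess}
A \emph{cube} $Q$ of size $\ell=\ell(Q)=2^{-j}$ means the product of a half-open dyadic cube of side $\ell$ in $\R^k$ and a half-open dyadic interval of length $\ell^2$. The concentric open box with sides $\lambda\ell$ and $(\lambda\ell)^2$ is denoted by $\lambda Q$. Note that $3Q'\subset2Q$ if $Q'\subsetneq Q$, and that $\PB_{\ell(Q)}(z)\subset3Q$ if $z\in Q$. Let $Q_0:=[0,1)^{k+1}$.

\begin{proposition}\label{cz}
Let $f$ be admissible near the closure of $3Q_0$, and let $\zeta$ be a smooth function supported in the interior of $Q_0$. Assume one of the following.
\begin{enumerate}
\item[(I)] $f$ is independent of $t$, and $p=q=2$.
\item[(II)] $\nabla^2f\in L^2_{loc}$, and either $2<p=q<4$, or $m=1$ and $p,q\in(2,\infty)$.
\end{enumerate}
Then $\|\nabla^2(\zeta f)\|_{L^{p,q}}\le C(1+\|u\|_{L^{p,q}(3Q_0)})$, where $C=C(n,L,p,q,\zeta,\sup_{3Q_0}|f|)$.
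\end{proposition}

The two cases have the same proof and are written together. Logically, case (I) comes first, and it involves only time-independent functions. Applied to the time slices of any admissible $f$, after scaling and subtracting a constant, it gives
\begin{equation}\label{w22}
\int_{\Omega'}|\nabla^2f(x,t)|^2\,dx\le C(\Omega',\Omega'')\Big(1+\int_{\Omega''}|h(x,t)|^2\,dx\Big)\quad\mbox{for $\Omega'\Subset\Omega''$ and a.e.~}t.
\end{equation}
We may therefore use \eqref{w22} when dealing with case (II).

Let $s:=(2k+2)/(k+2)$ in case (I) and $s:=2$ in case (II), so that $1<s<\min\{p,q\}$. For a cube $Q\subset Q_0$, define
\[
E(Q):=\Big(\fint_{3Q}|\nabla f-(\nabla f)_{3Q}|^2\Big)^{1/2},\qquad D(Q):=\ell(Q)\Big(\fint_{3Q}|u|^s\Big)^{1/s}.
\]
Freezing the coefficients in \eqref{system} produces an error of order $E^2/\ell$ at scale $\ell$. This is summable once $E$ decays like $\ell^{2/3}$, so our task is to control the scale at which such decay begins. We start with the unforced problem.

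\begin{lemma}\label{hom}
An admissible $f$ with $u=0$ is smooth outside a relatively closed set $\Sigma$ of parabolic Hausdorff dimension at most $k-2$. If $k=1$ or $m=1$, then $\Sigma=\emptyset$.
\end{lemma}
\begin{proof}
A Lipschitz function whose graph is stationary is smooth outside a closed set of dimension at most $k-4$, which is empty for $k\le3$. See \cite{Dim}; the result rests on \cite{Bar,FC}. For $m=1$ it is smooth by the De Giorgi--Nash theorem. This proves the lemma when $f$ is independent of $t$.

In general, \eqref{w22} and Lemma \ref{energy} show that the graphs form a unit density Brakke flow. Consider the parabolic blow-ups of $f$ at a point. By \eqref{en} with $P=0$ and by \eqref{w22}, their time derivatives and Hessians are bounded in $L^2_{loc}$. So a subsequence converges locally uniformly, with gradients converging in $L^2_{loc}$. Hence every tangent flow is, for a.e.~time, the unit density graph of a continuous entire function of slope at most $L$. Its slices for $t<0$ are $\sqrt{-t}\,M$, where $M$ is an entire Lipschitz graph with $h=-X^\perp/2$.

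If $M$ is a plane, comparison with shrinking spheres shows that the tangent flow remains in this plane for $t>0$. Being an entire graph, it is the static plane of multiplicity one. The local regularity theorem \cite{Br,KT,Ton} then shows that $f$ is smooth near the point. If $m=1$, then $M$ is smooth by the De Giorgi--Nash theorem, and a smooth entire graphical self-shrinker of codimension one is a plane \cite{EH,Wang}. So $\Sigma=\emptyset$ in this case.

For general $m$ we use White's stratification theorem \cite{Wh}. Outside a set of parabolic dimension at most $k-2$, which is empty if $k=1$, every point has a tangent flow for which
\begin{enumerate}
\item[(a)] $M$ is a stationary cone invariant along a subspace of dimension at least $k-3$, or
\item[(b)] $M$ is invariant along a subspace of dimension $k-1$.
\end{enumerate}
In case (a), the singular set of $M$ is invariant along the same subspace, so it is empty by the first paragraph. A smooth cone is a plane. In case (b), $M$ is the product of $\R^{k-1}$ and a bi-Lipschitz image $\gamma$ of a line, which satisfies $\gamma''=-\gamma^\perp/2$ in arclength. Differentiation shows that $|\gamma^\perp|^2e^{-|\gamma|^2/2}$ is constant. Since $\gamma$ is unbounded, the constant is $0$, and $M$ is again a plane.
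\end{proof}

\begin{lemma}\label{cpt}
Let $f_j$ be admissible on $3Q_0$, all as in case {\rm(I)} or all as in case {\rm(II)}. Write $E_j,D_j$ for their values of $E(Q_0),D(Q_0)$, and $P_j:=(\nabla f_j)_{3Q_0}$. Suppose that $E_j>0$ and $D_j/E_j\to0$. Then, for suitable constants $c_j$ and along a subsequence,
\[
w_j:=(f_j-P_jx-c_j)/E_j\to w\quad\mbox{and}\quad\nabla w_j\to\nabla w\quad\mbox{in }L^2_{loc}(3Q_0).
\]
Either $w$ is smooth, or $\nabla w$ is bounded and $w$ is smooth outside a set $\Sigma$ as in Lemma \ref{hom}.
\end{lemma}
\begin{proof}
The functions $\partial_tw_j$ vanish in case (I), and are bounded in $L^2_{loc}$ by \eqref{en} in case (II). Choose $c_j$ so that $(w_j)_{Q_0}=0$. Along a subsequence, $P_j\to P$, $E_j\to E_\infty$, and $w_j\to w$ weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc}$. By the Sobolev inequality, $w_j$ is bounded in $L^{s/(s-1)}_{loc}$.

Cover a given compact subset of $3Q_0$ by the cubes $Q$ of a small size $r$ which meet it. Let $\lambda_{j,Q}$ be the affine function of $x$ with the same mean and the same mean gradient as $w_j$ on $2Q$, and define $\lambda_Q$ likewise from $w$. Apply \eqref{tilt} to the graph of $f_j$, measuring the height from the graph of $P_jx+c_j+E_j\lambda_{j,Q}$. This plane has slope $(\nabla f_j)_{2Q}$. For slopes bounded by $L$, the distance of two planes is comparable to the difference of their slopes. Since $|h_j|\le|\partial_tf_j|+|u_j|$, we obtain
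\[
\int_Q|\nabla w_j-(\nabla w_j)_{2Q}|^2\le C\int_{2Q}\Big(\frac{|w_j-\lambda_{j,Q}|^2}{r^2}+r^2|\partial_tw_j|^2+\frac{|u_j|}{E_j}|w_j-\lambda_{j,Q}|\Big).
\]
The last term tends to $0$ as $j\to\infty$, because $u_j/E_j\to0$ in $L^s$. We sum over $Q$ and apply the Poincar\'e inequality
\[
r^{-2}\int_{2Q}|w-\lambda_Q|^2\le C\int_{2Q}(|\nabla w-(\nabla w)_{2Q}|^2+r^2|\partial_tw|^2)
\]
to find
\[
\limsup_{j\to\infty}\sum_Q\int_Q|\nabla w_j-(\nabla w_j)_{2Q}|^2\le Cr^2+C\sum_Q\int_{2Q}|\nabla w-(\nabla w)_{2Q}|^2.
\]
The right-hand side tends to $0$ with $r$. Since $(\nabla w_j)_{2Q}\to(\nabla w)_{2Q}$ for each $Q$, the gradients converge strongly.

If $E_\infty=0$, then $N(\nabla f_j)\to N(P)$ in $L^2$ and $(A(\nabla f_j)-A(P_j))/E_j\to DA(P)\nabla w$ in $L^1_{loc}$. By \eqref{system} and \eqref{lin}, $\mathsf L_Pw=0$, so $w$ is smooth. If $E_\infty>0$, then $f_j-c_j\to f_\infty:=Px+E_\infty w$ locally uniformly, with strongly convergent gradients. Also $h_j\rightharpoonup(0,\partial_tf_\infty)^\perp$ weakly in $L^s_{loc}$. We can thus pass to the limit in \eqref{fv}, integrated in time. So $f_\infty$ is admissible with $u=0$, and Lemma \ref{hom} applies.
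\end{proof}

Let $\sigma:=\infty$ in case (II) with $m=1$. Otherwise let $\sigma:=p$, so that $\sigma=p=q<4$. Define
\[
e(Q):=\frac{E(Q)^{3/2}}{\ell(Q)},\qquad b(Q):=\frac{\min\{1,D(Q)\}^{3/2}}{\ell(Q)}.
\]
For a disjoint family $\mathcal P$ of cubes, let $e_{\mathcal P}$ be the step function equal to $e(Q)$ on each $Q\in\mathcal P$, and define $b_{\mathcal P}$ in the same way.

\begin{lemma}\label{step}
There is $\kappa=\kappa(n,L,\sigma)\in\mathbb N$ such that each cube $Q\subset Q_0$ has a partition $\mathcal P$ into cubes of sizes between $2^{-\kappa}\ell(Q)$ and $\ell(Q)/2$ with
\[
\Leb^{k+1}(Q)^{-1/\sigma}\,\|e_{\mathcal P}\|_{L^\sigma(Q)}\le\tfrac14e(Q)+\kappa\,b(Q).
\]
\end{lemma}
\begin{proof}
By scaling, let $Q=Q_0$. Suppose that the claim fails for $\kappa=j$ and a function $f_j$. The partition into cubes of size $\frac12$ has $e_{\mathcal P}\le CE_j^{3/2}$, so
\[
j\min\{1,D_j\}^{3/2}<CE_j^{3/2}\le C(2L)^{3/2}.
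\]
Hence $E_j>0$ and $D_j/E_j\to0$, and we may take $w$ from Lemma \ref{cpt}. Divide the failed inequality by $E_j^{3/2}$ and let $j\to\infty$. With $e$ now computed from $w$, we get $\|e_{\mathcal P}\|_{L^\sigma}\ge\frac14$ for every finite partition $\mathcal P$ of $Q_0$ into smaller cubes.

If $w$ is smooth, the partition into cubes of size $\ell$ has $e_{\mathcal P}\le C\ell^{1/2}$, a contradiction for small $\ell$. Otherwise $\Sigma\ne\emptyset$, so $k\ge2$, $\sigma<4$, and $\Sigma$ has parabolic dimension less than $k+2-\sigma$. Given $\eps>0$, there are then finitely many disjoint cubes $Q_i\subsetneq Q_0$ with $\sum\ell(Q_i)^{k+2-\sigma}<\eps$ such that $Q_0\setminus\bigcup Q_i$ has positive distance from $\Sigma$. Divide this remainder into cubes of a small size $\ell$. Since $\nabla w$ is bounded, $e(Q_i)\le C/\ell(Q_i)$, and the resulting partition satisfies
\[
\|e_{\mathcal P}\|_{L^\sigma}^\sigma\le C\eps+C_\eps\ell^{\sigma/2}.
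\]
Choosing first $\eps$ and then $\ell$ small, we reach a contradiction again.
\end{proof}

Extend $u$ by zero outside $3Q_0$, and put
\[
u^*(z):=\sup_{r>0}\Big(\fint_{\PB_r(z)}|u|^s\Big)^{1/s},\qquad
\Lambda(z):=1+u^*(z)+\sup_{z\in Q\subset Q_0}e(Q).
\]
The parabolic maximal operator is dominated by the composition of the maximal operators in $x$ and in $t$. It is therefore bounded on $L^{p/s,q/s}$ \cite{Bag}, and $\|u^*\|_{L^{p,q}}\le C\|u\|_{L^{p,q}}$.

\begin{lemma}\label{lambda}
We have $\|\Lambda\|_{L^{p,q}(Q_0)}\le C(1+\|u\|_{L^{p,q}})$. For each $z\in Q_0$ with $\Lambda=\Lambda(z)<\infty$, there is a matrix $P=P(z)$ with $|P|\le L$ such that, for all $\rho>0$,
\begin{equation}\label{decay}
\rho^{-k-2}\int_{\PB_\rho(z)\cap Q_0}(|\nabla f-P|^2+\rho^2|\partial_tf|^2)\le C\{(\rho\Lambda)^{4/3}+(\rho\Lambda)^2\}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal P_0:=\{Q_0\}$, and obtain $\mathcal P_{j+1}$ by applying Lemma \ref{step} to each cube of $\mathcal P_j$. Write $e_j$ and $b_j$ for the corresponding step functions. Every cube $Q\subset Q_0$ is contained in a cube of some $\mathcal P_j$ of size at most $2^\kappa\ell(Q)$. Hence $\sup_{Q\ni z}e(Q)\le C\sup_je_j(z)$. Since $D(Q)\le C\ell(Q)u^*(z)$ for $z\in Q$, we have $b_j\le Cu^*$ and, for finite $\sigma$,
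\[
\sum_jb_j^\sigma\le\sum_{\ell\in2^{\mathbb Z}}\ell^{-\sigma}\min\{1,C\ell u^*\}^{3\sigma/2}\le C(u^*)^\sigma.
\]
If $\sigma=\infty$, then
\begin{equation}\label{iter}
e_{j+1}\le\tfrac14e_j+\kappa\,b_j\quad\mbox{on }Q_0,
\end{equation}
and so $\sup_je_j\le C(1+u^*)$. If $\sigma<\infty$, then $\int e_{j+1}^\sigma\le\frac12\int e_j^\sigma+C\int b_j^\sigma$, and so $\sum_j\int e_j^\sigma\le C(1+\int(u^*)^\sigma)$. In both cases the first claim follows.

For $z\in Q\subset Q_0$, we have $E(Q)\le(\ell(Q)\Lambda)^{2/3}$. Summing a geometric series, we see that $(\nabla f)_{3Q}$ converges to some $P$ as $Q$ shrinks to $z$, with $|(\nabla f)_{3Q}-P|\le C(\ell(Q)\Lambda)^{2/3}$. Therefore $\fint_{\PB_\rho(z)}|\nabla f-P|^2\le C(\rho\Lambda)^{4/3}$ for $\rho\le1$. The term with $\partial_tf$ is present only in case (II), where $s=2$. There \eqref{en}, with a cutoff function in $\PB_{2\rho}(z)$, gives \eqref{decay} for $\rho\le\frac12$. For $\rho>\frac12$, use $|\nabla f|\le L$ and the bound $\int_{Q_0}|\partial_tf|^2\le C\Lambda^2$, which also follows from \eqref{en}.
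\end{proof}

\begin{proof}[Proof of Proposition \ref{cz}]
Write $\psi_r(x,t):=r^{-k-2}\psi(x/r,t/r^2)$, where $r$ runs through $2^{\mathbb Z}$. Fix $\psi$ such that $\hat\psi\in C^\infty_c(\R^{k+1}\setminus\{0\})$ and $\sum_r\widehat{\psi_r}=1$ away from the origin. We use the Littlewood--Paley inequalities
\begin{equation}\label{lp}
\Big\|\Big(\sum_r|\Psi_r*F|^2\Big)^{1/2}\Big\|_{L^{p,q}}\le C\|F\|_{L^{p,q}},\qquad
\|F\|_{L^{p,q}}\le C\Big\|\Big(\sum_r|\psi_r*F|^2\Big)^{1/2}\Big\|_{L^{p,q}}.
\end{equation}
The first holds uniformly for $\hat\Psi$ in bounded subsets of $C^\infty_c(\R^{k+1}\setminus\{0\})$, by the multiplier theorem for mixed norms \cite{Liz} and Khintchine's inequality. The second follows by duality. It applies to any distributional derivative $F$ of an $L^2$ function, and shows that $F\in L^{p,q}$ when the right-hand side is finite.

Fix indices $a,b$ and let $F:=\partial_{ab}(\zeta f)$. For $z\notin Q_0$, putting both derivatives on $\psi_r$ shows that the square function of $F$ is at most $C(1+d(z,0))^{-k-4}$, which is in $L^{p,q}$. So let $z\in Q_0$ with $\Lambda=\Lambda(z)<\infty$. Since $\nabla(\zeta f)$ is bounded, $|\psi_r*F|\le C/r$, and hence
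\begin{equation}\label{large}
\sum_{r>1/\Lambda}|\psi_r*F(z)|^2\le C\Lambda^2.
\end{equation}

For the small scales we freeze the coefficients. Let $|P|\le L$ and
\[
R_P:=A(\nabla f)-A(P)-DA(P)(\nabla f-P),\qquad\mbox{so that }|R_P|\le C|\nabla f-P|^2.
\]
By \eqref{system} and \eqref{lin}, $\mathsf L_P(\zeta f)=G_P+V_P$, where
\begin{align*}
G_P&:=\zeta N(P)^{-1}G+f\,\mathsf L_P\zeta-2a^{ij}(P)\,\partial_i\zeta\,\partial_jf,\\
V_P&:=\zeta N(P)^{-1}\{(N(P)-N(\nabla f))\,\partial_tf+\dv R_P\}.
\end{align*}
Define a kernel $\Psi^P$ by
\[
\widehat{\Psi^P}(\eta,\tau):=\frac{-\eta_a\eta_b\,\hat\psi(\eta,\tau)}{\sqrt{-1}\,\tau+a^{ij}(P)\eta_i\eta_j}.
\]
The factor multiplying $\hat\psi$ is invariant under parabolic scaling, so
\begin{equation}\label{split}
\psi_r*F=\Psi^P_r*G_P+\Psi^P_r*V_P\quad\mbox{for all $r$ and $P$.}
\end{equation}
The kernels $\Psi^P$ and their derivatives in $P$ have Fourier transforms in bounded subsets of $C^\infty_c(\R^{k+1}\setminus\{0\})$.

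Take $P=P(z)$ and $r\le1/\Lambda\le1$. Integrate the divergence in $V_P$ by parts, and use the rapid decay of $\Psi^P$ and then \eqref{decay} with $\rho=2^ir$. This gives
\begin{align*}
|\Psi^P_r*V_P(z)|&\le C\sum_{i\ge0}2^{-3i}(2^ir)^{-k-2}\int_{\PB_{2^ir}(z)\cap Q_0}\Big(|\nabla f-P||\partial_tf|+\frac{|\nabla f-P|^2}r\Big)\\
&\le\frac Cr\sum_{i\ge0}2^{-3i}\{(2^ir\Lambda)^{4/3}+(2^ir\Lambda)^2\}\le C\Lambda\,(r\Lambda)^{1/3}.
\end{align*}
The squares of these bounds add up to at most $C\Lambda^2$. With \eqref{large} and \eqref{split}, we conclude that, a.e.~on $Q_0$,
\begin{equation}\label{square}
\Big(\sum_r|\psi_r*F|^2\Big)^{1/2}\le C\Lambda+\Big(\sum_r\sup_{|P|\le L}|\Psi^P_r*G_P|^2\Big)^{1/2}.
\end{equation}
By the embedding $W^{km,1}\subset L^\infty$ in the variable $P\in\R^{km}$ and Minkowski's inequality, the last term is at most
\[
C\sum_{j=0}^{km}\int_{|P|\le L}\Big(\sum_r|\nabla_P^j(\Psi^P_r*G_P)|^2\Big)^{1/2}dP.
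\]
Each $\nabla_P^jG_P$ is supported in $Q_0$ and bounded by $C(1+|u|)$. By Leibniz's rule and the first inequality of \eqref{lp}, the $L^{p,q}$ norm of this expression is at most $C(1+\|u\|_{L^{p,q}})$. The proposition now follows from \eqref{square}, Lemma \ref{lambda} and the second inequality of \eqref{lp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{dt}, $f$ is admissible and $v=(0,\partial_tf)^\perp$. Integrating \eqref{w22} in time gives $\nabla^2f\in L^2_{loc}$. By Lemma \ref{energy}, $\xi=0$ and $h$ is given by \eqref{classical}, so \eqref{pde} holds a.e. This proves (1).

Case (II) of Proposition \ref{cz}, applied after scaling around each point, gives $\nabla^2f\in L^{p,q}_{loc}$ for $2<p=q<4$, and for all $p,q>2$ if $k=n-1$. The same then holds for $\partial_tf$ by \eqref{pde}. This proves (2) and the first alternative of (3).

Finally, let $k=n-1$ and assume \eqref{power2}. The only exponents not yet covered are $p=2$ and $q>4$, with $k=1$, so that $\alpha<\frac12$. H\"older's inequality gives $D(Q)\le C\ell(Q)^\alpha$ with $s=2$, and hence $b(Q)\le C\ell(Q)^{3\alpha/2-1}$. The proof of \eqref{iter} used only $m=1$ and $\nabla^2f\in L^2_{loc}$. Iterating it gives $e(Q)\le C\ell(Q)^{3\alpha/2-1}$, that is, $E(Q)\le C\ell(Q)^\alpha$. By Campanato's criterion, $\nabla f$ is locally H\"older continuous in space-time. For graphs with continuous gradient, $u\in L^{p,q}_{loc}$ implies $\partial_tf,\nabla^2f\in L^{p,q}_{loc}$ by the linear theory, see \cite[Section 3]{MTT} and \cite{Mot}.
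\end{proof}

\end{document}
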